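\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[authoryear,round]{natbib}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{fact}{Fact}
\newcommand{\F}{\mathbb{F}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\lsb}{\mathrm{lsb}}
\newcommand{\Gb}{\mathsf{Gb}}
\newcommand{\Prep}{\mathsf{Prepare}}
\newcommand{\Encode}{\mathsf{Encode}}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bs}{\mathbf{s}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bmu}{\boldsymbol{\mu}}

\title{Indistinguishability Obfuscation from\\ Learning Parity with Noise and Bilinear Maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Indistinguishability obfuscation (iO) is known to follow from the subexponential hardness of three well-studied problems: the decision linear problem (DLIN) in bilinear groups, learning parity with noise (LPN) over a large prime field, and either a pseudorandom generator in $\mathsf{NC}^0$ with polynomial stretch or sparse LPN. It has remained open whether the third assumption is needed. We show that it is not. Subexponential DLIN and LPN imply iO for all polynomial-size circuits, and their polynomial versions imply collusion-resistant functional encryption. The main step is a method for evaluating branching programs of any polynomial length on ordinary LPN ciphertexts, with preprocessing that is sublinear in the number of evaluations. The method switches keys through the thin matrix product data structure of Alman and Vassilevska Williams, applied alternately along two pairs of indices.
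\end{abstract}

\section{Introduction}

Indistinguishability obfuscation (iO) compiles a circuit into an equivalent one that hides how the original was written. A large part of cryptography can be built from it, so it matters which assumptions it rests on. The constructions that are proved secure under well-studied assumptions use at least three of them, and one of the three always asserts the hardness of a problem with local constraints. This raises two questions. First, can the local assumption be removed, with nothing put in its place? Second, can one evaluate functions of high degree on ciphertexts protected only by sparse noise, when every step of the computation spreads that noise? We answer the first question affirmatively. We do so by answering the second in the setting that obfuscation requires, where the encryptor may supply a sublinear amount of advice.

\subsection{Obfuscation in Cryptography}

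An indistinguishability obfuscator is an efficient randomized compiler that preserves the function computed by a circuit, and whose outputs on two equivalent circuits of equal size are computationally indistinguishable \citep{bgi01}. The first candidate was given by \citet{ggh13}, and \citet{sw14} showed how widely the notion can be applied. For several years all candidates relied on assumptions introduced for the purpose.

\citet{jls21} gave the first construction from established assumptions. They used bilinear groups, learning with errors, learning parity with noise (LPN) over a large prime field, and a Boolean pseudorandom generator in $\mathsf{NC}^0$ with polynomial stretch. \citet{jls22} removed learning with errors, leaving the decision linear assumption (DLIN), LPN and the local generator. \citet{rvv24} replaced the generator by sparse LPN over $\F_2$, in which each equation involves only a constant number of unknowns. A separate line of work seeks constructions from lattices, but needs assumptions beyond learning with errors \citep{gp21,ww21}.

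\subsection{Learning Parity with Noise in Obfuscation}

In these constructions obfuscation is obtained from functional encryption whose encryption circuit is polynomially smaller than the function being evaluated. Bilinear maps provide such encryption for computations of degree two in the secret data. The role of LPN is to lower the degree of a computation to two.

The first obstacle to using LPN alone is that the known degree reduction handles only constant degree. Evaluating a polynomial of degree $d$ under a secret of dimension $k$ requires about $k^{d/2}$ monomials in the secret. A general computation can be garbled into one of constant degree, but the garbling consumes many random bits, and these too must be generated in constant degree. This is the purpose of the local assumption.

The second obstacle is that the usual remedy for a growing secret fails. Key switching \citep{bv11} restores the dimension of the secret after each multiplication by taking a combination of about $k$ fresh ciphertexts. At noise rate $k^{-\delta}$, such a combination almost surely contains an error. Sparse LPN avoids the problem because the combinations are short \citep{dijl23,chkv25}. In ordinary LPN they are dense.

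\subsection{Foundations of the Proposed Approach}

We keep the overall design of \citet{jls21,jls22}. From their work we take the encryption of a seed by LPN, the correction of rare errors by low-rank matrices, and the use of repetition and sorting networks to keep the encryption circuit small. As in \citet{bgi16}, we multiply a running value only by input values. To shorten the combinations in key switching we use the data structure of \citet{avw26}, which builds on \citet{sch81} and \citet{cop82}. After preprocessing that is polynomially smaller than the product of two thin matrices, it expresses each entry of the product through a few stored values. We need this data structure with an arbitrarily large saving and in a particular algebraic form, so we derive that version in the appendix. The construction is theirs.

Our contributions are as follows. First, we show how to use the data structure for key switching any polynomial number of times, with a state that grows only additively at each step (Proposition~\ref{prop:encode}). Second, we generate the randomness for garbling from a second, smaller instance of LPN, and obtain sublinear functional encryption (Theorem~\ref{thm:fe}). Finally, known transformations give the main result.

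\begin{theorem}\label{thm:main}
Assume DLIN in symmetric bilinear groups of prime order $p$. Assume LPN over $\F_p$ with polynomially many samples and noise rate $k^{-\delta}$, where $k$ is the dimension and $\delta>0$ is an arbitrarily small constant.
\begin{enumerate}
\item[(a)] If both assumptions hold subexponentially, there is an indistinguishability obfuscator for all polynomial-size circuits.
\item[(b)] If both hold polynomially, there is collusion-resistant public-key functional encryption for all polynomial-size circuits.
\end{enumerate}
\end{theorem}

These are two of the three assumptions of \citet{jls22}, and also two of the three assumptions of \citet{rvv24}.

\section{Computing on LPN Ciphertexts}

Let $\lambda$ be the security parameter, always assumed sufficiently large. We work with a symmetric bilinear group of prime order $p$, where $\lambda\le\log_2p\le\lambda^{O(1)}$, and write $\F=\F_p$. The DLIN assumption \citep{bbs04} says that, for a generator $\mathsf g$ and uniform $a,b,u,v,z\in\F$,
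\[
(\mathsf g^a,\mathsf g^b,\mathsf g^{au},\mathsf g^{bv},\mathsf g^{u+v})\ \approx\ (\mathsf g^a,\mathsf g^b,\mathsf g^{au},\mathsf g^{bv},\mathsf g^{z}).
\]
\emph{Noise of rate $\eta$} has independent coordinates, each uniform in $\F$ with probability $\eta$ and zero otherwise. The LPN assumption \citep{ips09,bcgi18} says that there is a constant $\delta\in(0,1)$ such that, for all polynomially bounded $k\ge\log_2p$ and $k'$,
\[
(A,\ A\bs+\be)\ \approx\ (A,\ \mathbf u).
\]
Here $A\in\F^{k'\times k}$, $\bs\in\F^k$ and $\mathbf u\in\F^{k'}$ are uniform, and $\be$ is noise of rate $k^{-\delta}$.

The symbol $\approx$ means that every polynomial-size distinguisher has negligible advantage. In the subexponential version the advantage is at most $2^{-\lambda^{c}}$ for a fixed constant $c>0$. All our reductions run in polynomial time, lose a polynomial factor in advantage, and add statistical errors of $2^{-\Omega(\lambda)}$. The security statements we prove therefore hold in both versions.

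Circuit size counts inputs, random bits, hardwired constants, gates and outputs. All circuits are constructible in polynomial time. The notation $\tO$ hides a fixed polynomial in $\lambda$ and in the logarithms of the sizes involved, so a field operation costs $\tO(1)$.

An \emph{arithmetic branching program} in a vector $P$ is a product of polynomially many matrices, with entries affine in $P$, whose value is a scalar. We call a function of a public vector $P$ and a secret vector $S$ \emph{admissible} if it has the form
\begin{equation}\label{eq:adm}
g(P,S)=\sum_{a,b}g_{ab}(P)\,S_aS_b,
\end{equation}
where each $g_{ab}$ is an arithmetic branching program of polynomial size. The vector $S$ will always contain the constant $1$, so linear terms are allowed. Sums of admissible functions are admissible.

\subsection{Correction of Sparse Errors}

A computation on LPN ciphertexts gives a wrong answer whenever it touches a noisy coordinate. \citet{jls21} repair these answers by observing that a sparse matrix has low rank, and is thus a quadratic function of a short secret. We use the following form of this idea.

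Suppose a computation is repeated $H^2$ times, with the repetitions indexed by $\nu\in[H]^2$. A \emph{noise list} consists of at most $\lambda$ pairs $(\nu,\text{value})$ with distinct $\nu$. It describes the noise at one position across all repetitions, and unlisted values are zero.

\begin{lemma}\label{lem:sparse}
\begin{enumerate}
\item[(a)] If $\eta\le H^{-2}$ and $1/\eta$ is polynomially bounded, a circuit of size $\tO(1)$ samples a noise list within statistical distance $2^{-\Omega(\lambda)}$ of noise of rate $\eta$ on $[H]^2$.
\item[(b)] Let $\mathcal T,\mathcal E,\mathcal O$ be index sets. For each $o\in\mathcal O$ fix a set $\mathcal E_o\subseteq\mathcal E$ and a Boolean circuit $C_o$ of size at most $q$. The circuit reads fixed entries of a table $\tau\in\F^{\mathcal T}$ and the entries in $\mathcal E_o$ of a vector $\be\in\F^{\mathcal E}$, and it outputs a field element. Then there is a circuit of size
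\[
\tO\bigl(H^2|\mathcal T|+|\mathcal E|+Hq^2|\mathcal O|\bigr)
\]
with the following property. Its inputs are tables $\tau_\nu$ and vectors $\be_\nu$ for $\nu\in[H]^2$, the latter given by one noise list per position. If $C_o(\tau_\nu,\be_\nu)=0$ for all $(o,\nu)$ such that $\be_\nu$ vanishes on $\mathcal E_o$, then it outputs matrices $U_o,V_o\in\F^{H\times\lambda q}$ with
\[
[U_oV_o^{\top}]_\nu=C_o(\tau_\nu,\be_\nu)\qquad\text{for all }o,\nu.
\]
\end{enumerate}
\end{lemma}

The proofs of all three lemmas in this paper are given in the appendix.

\subsection{Decomposition of Thin Products}

An entry of the product of an $N\times r$ matrix and an $r\times N$ matrix is a sum of $r$ terms. The next lemma replaces it by a sum of at most $2r^{\epsilon}$ terms, taken from arrays much smaller than the product.

\begin{lemma}[after \citealp{avw26}]\label{lem:thin}
Fix constants $\epsilon>0$ and $c\ge1$. For all large $r$ one can construct, in time $\poly(r)$, integers $N$ and $D$ with $r^c\le N\le\poly(r)$ and $D\le r^\epsilon$, a set $\mathcal C$, and maps $\pi_d,\phi_d,\psi_d:[N]^2\to\mathcal C$ for $d\in[D]$, with the following property. For $X\in\F^{N\times r}$ and $Y\in\F^{r\times N}$ there are arrays $\Pi(X,Y),\Phi(X),\Psi(Y)\in\F^{\mathcal C}$ such that
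\begin{equation}\label{eq:thin}
[XY]_{ij}=\sum_{d=1}^D\Pi(X,Y)[\pi_d(i,j)]+\sum_{d=1}^D\Phi(X)[\phi_d(i,j)]\;\Psi(Y)[\psi_d(i,j)].
\end{equation}
The three arrays are computed by an arithmetic circuit of size at most $N^2/r^c$. In particular $|\mathcal C|\le N^2/r^c$.
\end{lemma}

Three features of \eqref{eq:thin} will matter. The positions that are read do not depend on the matrices. The coefficients in the first sum are all $1$. The array $\Psi(Y)$ does not depend on $X$.

\subsection{The Alternating Approach}\label{sec:alt}

A \emph{program} of width $W$ and length $\ell$ is a function of $\sigma\in\{0,1\}^\ell$ of the form
\[
F(\sigma)=\Bigl[\prod_{t=1}^{\ell}\bigl(T_{t,0}+\sigma_tT_{t,1}\bigr)\Bigr]_{11},\qquad T_{t,0},T_{t,1}\in\F^{W\times W}.
\]
We show how to evaluate many public programs on many secret inputs by admissible functions.

\begin{proposition}\label{prop:encode}
There is a constant $C$ with the following property. For every polynomially bounded integer $B\ge\max\{\log_2p,\ell,W\}$ there are $N_1,N_2\in[B,B^C]$ and a randomized polynomial-time algorithm $\Prep$. Given programs $F_1,\dots,F_{N_1}$ of width $W$ and length $\ell$, it outputs admissible functions $g_{ij}$ and a randomized circuit $\Encode$ such that, for all $\sigma^{(1)},\dots,\sigma^{(N_2)}$ and $(P,S)\leftarrow\Encode(\sigma^{(1)},\dots,\sigma^{(N_2)})$:
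\begin{enumerate}
\item[(a)] $g_{ij}(P,S)=F_i(\sigma^{(j)})$ for all $i\in[N_1]$ and $j\in[N_2]$, with probability one;
\item[(b)] $\Encode$ has size at most $N_1N_2/B$;
\item[(c)] under LPN, $P$ is indistinguishable from uniform, even given the inputs and the output of $\Prep$.
\end{enumerate}
\end{proposition}

We give the construction and prove (a) here. Parts (b) and (c) are proved in Section~\ref{sec:eval}.

\subsubsection{Parameters and State}

Let $c_1$ be an integer constant, to be fixed in Section~\ref{sec:size}, and set
\[
H=B^{c_1},\qquad k=\lceil H^{2/\delta}\rceil,\qquad r=2k+2 .
\]
Then $k^{-\delta}\le H^{-2}$ and $H^2\le r\le B^{3c_1/\delta}$. We apply Lemma~\ref{lem:thin} with $\epsilon=\delta/(3c_1)$ and $c=2$. This gives $D\le B$, $N\ge r^2$ and $|\mathcal C|\le N^2/r^2$.

Take $N_1=N^2$ and $N_2=N^2H^2$. Programs are indexed by pairs $(i_0,i_1)\in[N]^2$, and inputs by triples $(j_0,j_1,\nu)\in[N]^2\times[H]^2$. The repetitions $\nu$ use the same public matrices, with independent secrets and noise. We suppress $\nu$ for now. For a position $\iota=(i_0,j_0,i_1,j_1)$, the $t$th factor of the program is
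\[
T_t(\iota)=T_{t,0}(i_0,i_1)+\sigma_t(j_0,j_1)\,T_{t,1}(i_0,i_1).
\]

At odd steps $t$ the pair $(i_0,j_0)$ is called \emph{active} and $(i_1,j_1)$ \emph{passive}. At even steps the roles are exchanged. Within a step we write $(i,j)$ for the active pair and $(i',j')$ for the passive pair.

The encoder samples uniform secrets $\bs_t(j)\in\F^k$ for $t\in[\ell]$ and $j\in[N]$. Put $\bs_0(j)=\mathbf 0$ and $\bar\bs_t(j)=(1,\bs_t(j))$. The state after step $t$ is a matrix $Z_t(\iota)$ with $W$ columns and
\[
\omega_t=1+t(D+1)W
\]
rows. It is used in the analysis, and the encoder never writes it out for all $\iota$. We maintain the following invariant. At the start of step $t$,
\begin{equation}\label{eq:inv}
[Z_{t-1}(\iota)]_{uw}=\bigl\langle\ba_{uw}(i,i',j'),\ \bar\bs_{t-1}(j)\bigr\rangle,
\end{equation}
where the vectors $\ba_{uw}$ are determined by $\Prep$ and \emph{do not depend on $j$ or $\nu$}. The initial state $Z_0=(1,0,\dots,0)$ satisfies this.

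\subsubsection{Multiplication}

Fix the passive pair. Let $Y\in\F^{r\times N}$ have $j$th column $(\bar\bs_{t-1}(j),\ \sigma_t\bar\bs_{t-1}(j))$. Let $X_{uw}\in\F^{N\times r}$ have $i$th row
\[
\Bigl(\sum_{w'}[T_{t,0}]_{w'w}\,\ba_{uw'},\ \ \sum_{w'}[T_{t,1}]_{w'w}\,\ba_{uw'}\Bigr).
\]
These matrices are well defined, because $\sigma_t$ does not depend on $i$, while $T_{t,0}$, $T_{t,1}$ and $\ba_{uw'}$ do not depend on $j$. By \eqref{eq:inv},
\[
[Z_{t-1}(\iota)T_t(\iota)]_{uw}=[X_{uw}Y]_{ij}.
\]
The matrices $X_{uw}$ are determined by $\Prep$, and the matrix $Y$ is the same for every $(u,w)$.

The encoder computes the vector
\[
\bc_t(i',j')=\Bigl(\bigl(\Pi(X_{uw},Y)\bigr)_{u\in[\omega_{t-1}],\,w\in[W]},\ \Psi(Y)\Bigr),
\]
which has length $m_t=(\omega_{t-1}W+1)|\mathcal C|$. Write any vector of this length in the same block form, $\bv=((\bv_{uw}),\bv_\circ)$. Define $\omega_{t-1}\times W$ matrices $\Gamma_\iota(\bv)$ and $\Phi_{\iota,d}$, and scalars $\Psi_{\iota,d}(\bv)$, by
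\begin{gather*}
[\Gamma_\iota(\bv)]_{uw}=\sum_{d=1}^D\bv_{uw}[\pi_d(i,j)],\qquad
[\Phi_{\iota,d}]_{uw}=\Phi(X_{uw})[\phi_d(i,j)],\\
\Psi_{\iota,d}(\bv)=\bv_\circ[\psi_d(i,j)].
\end{gather*}
The map
\[
\mathcal D_\iota(\bv)=\Gamma_\iota(\bv)+\sum_{d=1}^D\Psi_{\iota,d}(\bv)\,\Phi_{\iota,d}
\]
is linear, is determined by $\Prep$, and reads at most $(\omega_{t-1}W+1)D$ coordinates of $\bv$. Equation \eqref{eq:thin} says that
\begin{equation}\label{eq:mult}
Z_{t-1}(\iota)T_t(\iota)=\mathcal D_\iota\bigl(\bc_t(i',j')\bigr).
\end{equation}

\subsubsection{Key Switching}

The algorithm $\Prep$ samples uniform matrices $A_t(i')\in\F^{m_t\times k}$ for $i'\in[N]$. The encoder publishes
\begin{equation}\label{eq:publish}
\bb_t(i',j')=\bc_t(i',j')-\bmu_t(i',j')+\be_t(i',j'),\qquad \bmu_t(i',j')=A_t(i')\,\bs_t(j').
\end{equation}
Here $\be_t$ is noise of rate $k^{-\delta}$, sampled across the repetitions by Lemma~\ref{lem:sparse}(a). Omitting the argument $(i',j')$, define
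\begin{equation}\label{eq:GZ}
G_t(\iota)=\Bigl[\,I_{\omega_{t-1}}\ \Big|\ \Phi_{\iota,1}\ \Big|\cdots\Big|\ \Phi_{\iota,D}\ \Big|\ \mathcal D_\iota(\bb_t)\,\Bigr],
\qquad
Z_t(\iota)=\begin{bmatrix}\Gamma_\iota(\bmu_t)\\ \Psi_{\iota,1}(\bmu_t)\,I_W\\ \vdots\\ \Psi_{\iota,D}(\bmu_t)\,I_W\\ I_W\end{bmatrix}.
\end{equation}
The entries of $G_t(\iota)$ are affine in $\bb_t$, with coefficients determined by $\Prep$. The matrix $Z_t(\iota)$ has $\omega_{t-1}+(D+1)W=\omega_t$ rows.

Each entry of $Z_t(\iota)$ is either a constant or a sum of coordinates of $A_t(i')\bs_t(j')$, at positions determined by $(i,j)$. It therefore equals $\langle\ba(i',i,j),\bar\bs_t(j')\rangle$ for a vector $\ba$ that is determined by $A_t$ and does not depend on $j'$ or $\nu$. Since $(i',j')$ is active at step $t+1$, this is exactly the invariant \eqref{eq:inv} for that step.

By \eqref{eq:mult}, \eqref{eq:publish} and \eqref{eq:GZ},
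\begin{equation}\label{eq:step}
G_t(\iota)Z_t(\iota)=\mathcal D_\iota(\bmu_t)+\mathcal D_\iota(\bb_t)=Z_{t-1}(\iota)T_t(\iota)+\mathcal D_\iota(\be_t).
\end{equation}

\subsubsection{Decoding}

Let $\widehat F(\iota)$ be the first entry of the row vector $G_1(\iota)\cdots G_\ell(\iota)Z_\ell(\iota)$. By the invariant, it is a linear function of one of the vectors $\bar\bs_\ell(j)$. Its coefficients are arithmetic branching programs in $\bb_1,\dots,\bb_\ell$.

Let $\mathcal E_\iota$ be the set of noise coordinates read by the maps $\mathcal D_\iota$ of the $\ell$ steps. If the noise vanishes on $\mathcal E_\iota$, then applying \eqref{eq:step} for $t=\ell,\ell-1,\dots,1$ gives
\[
G_1(\iota)\cdots G_\ell(\iota)Z_\ell(\iota)=Z_0\,T_1(\iota)\cdots T_\ell(\iota).
\]
In that case $\widehat F(\iota)$ equals the true value $F(\iota)$ of the program.

We now restore the index $\nu$ and apply Lemma~\ref{lem:sparse}(b) with $\mathcal O=[N]^4$. The table $\tau_\nu$ holds the inputs, the vectors $\bb_1,\dots,\bb_\ell$ and the vectors $\bmu_\ell$ of repetition $\nu$. The circuit $C_\iota$ computes $F(\iota)-\widehat F(\iota)$ from this table by \eqref{eq:GZ}, with the matrices $T_{t,0}$, $T_{t,1}$ and $\Phi_{\iota,d}$ hardwired. We have just verified the hypothesis of the lemma, so the encoder obtains matrices $U_\iota,V_\iota$.

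The public output $P$ consists of all the vectors $\bb_t$. The secret output $S$ consists of the constant $1$, the final secrets $\bs_\ell$ of all repetitions, and the matrices $U_\iota,V_\iota$. The function
\[
g_{\iota,\nu}(P,S)=\widehat F_\nu(\iota)+[U_\iota V_\iota^\top]_\nu
\]
is admissible and always equals $F_\nu(\iota)$. This proves Proposition~\ref{prop:encode}(a).

\section{Encryption Algorithm and Obfuscation}

A single-key public-key functional encryption scheme is set up for a message length $n$ and a circuit size bound $M\le2^\lambda$. A key for a circuit $f$ of size at most $M$ must always decrypt an encryption of $x$ to $f(x)$. In the security game the adversary names $x_0,x_1$ and receives the public key and an encryption of one of them. It then receives a key for one circuit $f$ of its choice with $f(x_0)=f(x_1)$. The two cases must be indistinguishable. The scheme is \emph{sublinear} if, for a constant $\gamma>0$, its encryption circuit has size $M^{1-\gamma}\poly(\lambda,n)$, including the public key.

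\begin{theorem}\label{thm:fe}
Under DLIN and LPN there is a sublinear single-key public-key functional encryption scheme for all circuits. It is subexponentially secure if the assumptions are.
\end{theorem}

The bilinear map is used only through the following result on partially hiding functional encryption (PHFE).

\begin{fact}[\citealp{wee20}; see also \citealp{gjls21}]\label{fact:phfe}
Under DLIN there is a public-key scheme that encrypts pairs $(P,S)$ of vectors over $\F$ and issues keys for admissible functions \eqref{eq:adm}. A key for $g$ decrypts to $g(P,S)$ whenever this value lies in $\{0,1\}$. The public key and the encryption circuit have size $\tO(|P|+|S|)$. For any $(P,S)$ chosen independently of the public key, the public key, the ciphertext and polynomially many adaptively requested keys can be simulated from $P$, the requested functions and their values. The reduction runs in polynomial time and has polynomial loss.
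\end{fact}

The encryptor does not know $f$, so it prepares material from which any circuit of size $M$ can later be garbled. We use a standard two-layer form of Yao's garbling for this purpose \citep[compare][]{ajs15,jls22}.

\begin{lemma}\label{lem:garble}
Under DLIN and LPN there are $R=\poly(\lambda,n)$, with $R\ge\max\{n,\log_2p\}$, and a function
\[
\Gb:\{0,1\}^n\times\{0,1\}^R\times\{0,1\}^R\to\{0,1\}^R,
\]
each of whose output bits has a Boolean formula of size at most $R$, with the following property. From any circuit $f$ of size at most $M$ one can efficiently compute sets $J_1,\dots,J_M\subseteq[R]$ such that
\begin{equation}\label{eq:garble}
\bigl(\Gb(x,K,\rho_\kappa)|_{J_\kappa}\bigr)_{\kappa\in[M]}
\end{equation}
can always be efficiently decoded to $f(x)$, given $f$. If $f(x_0)=f(x_1)$ and $K,\rho_1,\dots,\rho_M$ are uniform and independent, then the distributions \eqref{eq:garble} for $x_0$ and $x_1$ are indistinguishable.
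\end{lemma}

A sublinear encryptor cannot sample all the strings $\rho_\kappa$. We take them to be the low-order bits of a second family of LPN samples, of a smaller dimension $k_0$. The noiseless part of these samples is handled by Proposition~\ref{prop:encode}, and their noise by a second use of Lemma~\ref{lem:sparse}.

The indices $\kappa$ are divided into batches of size $M_0=N_1N_2H_0^2$. Within a batch we write $\kappa=(i,j,\nu)\in[N_1]\times[N_2]\times[H_0]^2$. Let $\lsb$ map each coordinate of a vector over $\F$ to the parity of its representative in $\{0,\dots,p-1\}$. For $\ba_i\in\F^{k_0}$, $\Theta_{j\nu}\in\F^{k_0\times R}$ and $\be_{ij\nu}\in\F^R$, put
\begin{equation}\label{eq:y}
\bar y_{ij\nu}=\Gb\bigl(x,K,\lsb(\Theta_{j\nu}^\top\ba_i)\bigr),\qquad
y_{ij\nu}=\Gb\bigl(x,K,\lsb(\Theta_{j\nu}^\top\ba_i+\be_{ij\nu})\bigr).
\end{equation}

Inner products modulo $p$ have circuits of logarithmic depth \citep{bch86}. Hence each bit $\bar y_{ij\nu}[z]$ has a formula of size $\poly(k_0,R)$ in the bits of $(\ba_i,x,K,\Theta_{j\nu})$. By \citet{bar89}, it is computed by a program $F_i^z$ of width $5$ and length $\ell=\poly(k_0,R)$. In this program $\ba_i$ is hardwired, and the input $\sigma$ lists bits of $(x,K,\Theta_{j\nu})$ in an order that does not depend on $i$.

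The scheme is as follows.

\begin{description}
\item[Setup.] Sample uniform $\ba_1,\dots,\ba_{N_1}$. For each $z\in[R]$ run $\Prep(F_1^z,\dots,F_{N_1}^z)$, obtaining $\Encode^z$ and functions $g^z_{ij}$. Set up the PHFE scheme. The public key consists of the PHFE public key and the constants of the encryption circuit.

\item[Encryption of $x$.] Sample $K$. For each of the $\lceil M/M_0\rceil$ batches, carry out steps 1 to 3 with fresh randomness.
\begin{enumerate}
\item Sample uniform matrices $\Theta_{j\nu}$. For each $(i,j,z)$, sample a noise list of rate $k_0^{-\delta}$ describing $(\be_{ij\nu}[z])_\nu$.
\item For each $(z,\nu)$, run $\Encode^z$ on the inputs $(x,K,\Theta_{j\nu})_{j\in[N_2]}$, obtaining $(P_{z\nu},S_{z\nu})$.
\item By Lemma~\ref{lem:sparse}(b), compute matrices with $[U_{ijz}V_{ijz}^\top]_\nu=y_{ij\nu}[z]-\bar y_{ij\nu}[z]$ for all $i,j,z,\nu$.
\end{enumerate}
Let $P$ collect all the $P_{z\nu}$, and let $S$ collect all the $S_{z\nu}$, $U_{ijz}$ and $V_{ijz}$. Output a PHFE encryption of $(P,S)$.

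\item[Key for $f$.] Output $f$ and, for each $\kappa=(i,j,\nu)$ and each $z\in J_\kappa$, a PHFE key for the admissible function
\[
g^z_{ij}(P_{z\nu},S_{z\nu})+[U_{ijz}V_{ijz}^\top]_\nu
\]
of the batch containing $\kappa$.

\item[Decryption.] Apply all the PHFE keys, and decode by Lemma~\ref{lem:garble}.
\end{description}

By Proposition~\ref{prop:encode}(a), the key for $(\kappa,z)$ decrypts to the bit $y_\kappa[z]$. These bits form an instance of \eqref{eq:garble}, so decryption always returns $f(x)$.

\subsection{Obfuscation from the Encryption Scheme}

Theorem~\ref{thm:main} follows from Theorem~\ref{thm:fe} and the following known transformations.

\begin{fact}
A subexponentially secure sublinear single-key public-key functional encryption scheme for all circuits implies iO for all polynomial-size circuits \citep{aj15,bv18}. A polynomially secure one implies collusion-resistant public-key functional encryption for all polynomial-size circuits \citep{gs16,lm16}.
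\end{fact}

\subsection{Selection of the Parameters}\label{sec:par}

Let $h\ge R$ be an integer and let $c_2$ be an integer constant. Both are fixed in Section~\ref{sec:size}. Set
\[
H_0=h^{c_2},\qquad k_0=\lceil H_0^{2/\delta}\rceil,
\]
so that $k_0^{-\delta}\le H_0^{-2}$. Apply Lemma~\ref{lem:thin} with $r=k_0$, $\epsilon=\delta/(3c_2)$ and $c=1$. This gives a side length $N_0$, at most $h$ terms in each sum of \eqref{eq:thin}, and a circuit of size at most $N_0^2/H_0^2$.

Next apply Proposition~\ref{prop:encode} with $B=\max\{\ell,N_0,H_0\}$ to obtain $N_1$ and $N_2$. The choices are not circular: $\ell$ depends on $k_0$, and the larger dimension $k$ of Section~\ref{sec:alt} is chosen afterwards. Every parameter is polynomial in $h$, so $M_0\le h^{C_0}$ for a constant $C_0$.

\section{Efficiency and Security Evaluation}\label{sec:eval}

We now complete the proofs of Proposition~\ref{prop:encode} and Theorem~\ref{thm:fe}.

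\subsection{Circuit Size}\label{sec:size}

\subsubsection{Size of the Encoder}

In this paragraph the exponent in $B^{O(1)}$ does not depend on $c_1$. This is possible because $\lambda,\ell,W,D\le B$, and hence $\omega_t\le3B^3$.

Fix a step, a repetition and a passive pair. Forming $Y$ takes $Nr\le N^2/r$ field operations. Computing $\bc_t$ takes at most $\omega_{t-1}WN^2/r^2$ operations, by Lemma~\ref{lem:thin}. Computing $\bmu_t$ takes $O(km_t)\le B^{O(1)}N^2/r$ operations. Reading the noise from its lists and forming $\bb_t$ costs $\tO(m_t)$. These bounds cover the hardwired matrices and the sampling as well. Since $r\ge H^2$, the total over the $\ell$ steps, $H^2$ repetitions and $N^2$ passive pairs is $B^{O(1)}N^4$.

The same count shows that $H^2|\mathcal T|+|\mathcal E|\le B^{O(1)}N^4$ in the application of Lemma~\ref{lem:sparse}. Each circuit $C_\iota$ reads $B^{O(1)}$ entries and multiplies $O(\ell)$ matrices of dimension $B^{O(1)}$. It reads $\bmu_\ell$ from the table and computes no inner product of length $k$. Thus $q=B^{O(1)}$, and the corrections cost $B^{O(1)}HN^4$.

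The encoder therefore has size at most $B^{c_0}HN^4$, for an integer $c_0$ that does not depend on $c_1$. With $c_1=c_0+1$ this is $H^2N^4/B=N_1N_2/B$. This proves Proposition~\ref{prop:encode}(b).

\subsubsection{Size of the Encryption Circuit}

Consider one batch. Here the exponent in $h^{O(1)}$ does not depend on $c_2$. Step 2 costs at most $RH_0^2\cdot N_1N_2/B\le RH_0N_1N_2$.

For step 3, fix $(z,\nu)$. The $z$th coordinates of the vectors $\Theta_{j\nu}^\top\ba_i$ form an $N_1\times N_2$ matrix product with inner dimension $k_0$. Since $N_1,N_2\ge N_0$, we can cover it by at most $4N_1N_2/N_0^2$ blocks of side $N_0$, padding with zeros. The arrays of Lemma~\ref{lem:thin} for all these blocks are computed with at most $4N_1N_2/H_0^2$ operations.

Let $\tau_\nu$ hold $x$, $K$ and these arrays for all $z$. Forming all the tables costs $\tO(RN_1N_2)$. This bound also covers step 1, because the matrices $\Theta_{j\nu}$ are among the inputs just counted and there are $RN_1N_2$ noise lists.

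For $o=(i,j,z)$, let $\mathcal E_o$ be the $R$ noise positions belonging to $(i,j)$. The circuit $C_o$ recovers $\Theta_{j\nu}^\top\ba_i$ from at most $3hR$ table entries by \eqref{eq:thin}. It then evaluates bit $z$ of both strings in \eqref{eq:y} and subtracts. It has size $h^{O(1)}$, and it returns zero when $\be_{ij\nu}=\mathbf 0$. Since $|\mathcal O|=|\mathcal E|=RN_1N_2$, Lemma~\ref{lem:sparse}(b) implements step 3 in size $h^{O(1)}H_0N_1N_2$.

The lengths of $P$ and $S$ are bounded by the size of the circuit that produces them, so PHFE encryption contributes a factor $\tO(1)$. One batch thus costs at most $h^{c_3}H_0N_1N_2$, for an integer $c_3$ that does not depend on $c_2$. With $c_2=c_3+1$ this is $M_0/h$.

This fixes the constant $C_0$ of Section~\ref{sec:par}. Finally take $h=\max\{R,\lceil M^{1/C_0}\rceil\}$. Then $M_0\le\max\{R^{C_0},2^{C_0}M\}$, and the whole encryption circuit has size at most
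\[
\Bigl\lceil\frac{M}{M_0}\Bigr\rceil\frac{M_0}{h}\ \le\ \frac{M+M_0}{h}\ \le\ (1+2^{C_0})\,M^{1-1/C_0}+R^{C_0}.
\]
The scheme is therefore sublinear. Setup, key generation and decryption run in time $\poly(\lambda,n,M)$.

\subsection{Security}

Throughout this section we replace the noise lists by exactly independent noise, and sampled field elements by exactly uniform ones. This changes the distributions of $P$ and of the strings $y_\kappa$ by $2^{-\Omega(\lambda)}$. The replacement is made only in experiments that do not use $S$.

\subsubsection{Pseudorandomness of the Public Vector}

We replace the vectors $\bb_t$ by uniform vectors, in the order $t=\ell,\ell-1,\dots,1$. The vector $\bc_t$ depends only on the inputs, the choices of $\Prep$ and the secrets $\bs_{t-1}$. Within $P$, the secrets $\bs_t$ therefore affect only $\bb_t$ and, if $t<\ell$, $\bb_{t+1}$.

Suppose that $\bb_{t+1},\dots,\bb_\ell$ are already uniform, and fix $(j',\nu)$. Stack the matrices $A_t(i')$ for $i'\in[N]$ into one uniform matrix $A_t$. The stacked vectors $\bb_t(i',j')$ then equal the stacked vectors $\bc_t(i',j')$ plus
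\[
A_t\bigl(-\bs_t(j')\bigr)+\be .
\]
This is an LPN sample vector of dimension $k$ and length $Nm_t$, and its secret and noise appear nowhere else in the experiment. A reduction given $A_t$ and a challenge vector can sample everything else, including the full output of $\Prep$. So these coordinates of $P$ can be replaced by uniform ones. There are $\ell NH^2$ replacements in total. This proves Proposition~\ref{prop:encode}(c).

\subsubsection{Indistinguishability of Ciphertexts}

Start from the security game with message $x\in\{x_0,x_1\}$, and make three changes.

First, simulate the PHFE public key, ciphertext and keys by Fact~\ref{fact:phfe}. The pair $(P,S)$ is independent of the PHFE public key, as that fact requires. The adversary's view is now generated from the vectors $\ba_i$, the outputs of $\Prep$, the vector $P$, and the bits $y_\kappa[z]$ for $z\in J_\kappa$. We compute these bits directly from \eqref{eq:y}, so $S$ is no longer used.

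Second, replace the vectors $P_{z\nu}$ by uniform vectors, one at a time. The strings $y_\kappa$ do not depend on the coins of the encoders. We can therefore fix $K$, the vectors $\ba_i$, the matrices $\Theta_{j\nu}$ and the noise $\be_{ij\nu}$, and apply Proposition~\ref{prop:encode}(c). The reduction generates the other encodings itself, since it is given the circuit $\Encode^z$.

Third, replace the vectors $\Theta_{j\nu}^\top\ba_i+\be_{ij\nu}$ by uniform vectors. After the second change, $\Theta_{j\nu}$ and $\be_{ij\nu}$ enter the experiment only through these sums. Each column of each $\Theta_{j\nu}$ is the secret of an LPN instance whose matrix has rows $\ba_1,\dots,\ba_{N_1}$. A reduction that is given this matrix can run the setup, so a hybrid argument over the columns justifies the change.

The parity of a uniform field element is within statistical distance $1/p\le2^{-\lambda}$ of a uniform bit. Up to this error, the experiment now depends on $x$ only through \eqref{eq:garble}, with uniform $K$ and $\rho_\kappa$. Nothing the adversary sees before choosing $f$ depends on $x$, $K$ or the $\rho_\kappa$. By Lemma~\ref{lem:garble}, the cases $x=x_0$ and $x=x_1$ are indistinguishable. This proves Theorem~\ref{thm:fe}, and with it Theorem~\ref{thm:main}.

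\section{An Illustrative Example}

For a public string $\alpha\in\{0,1\}^\ell$, consider the program of width one
\[
F_\alpha(\sigma)=\prod_{t=1}^\ell(1-2\alpha_t\sigma_t)=(-1)^{\langle\alpha,\sigma\rangle}.
\]
Its degree over $\F$ can be as large as $\ell$, so direct evaluation on LPN ciphertexts would need about $k^{\ell/2}$ secret monomials.

In our construction the state after one step is a column with $D+2$ entries. One entry is a sum of masks of $\Pi$ values, $D$ entries are masks of $\Psi$ values, and the last is the constant $1$. In the second step each entry is multiplied by $1-2\alpha_2\sigma_2$ and decomposed again. If the entries were decomposed separately, the state would have $(D+2)^t$ entries after $t$ steps. However, all the products have the same right factor $Y$, so they read the same $D$ values of $\Psi(Y)$. The coefficients that distinguish them are public and move into $G_t$. The state thus grows by only $D+1$ entries per step.

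An output depends on $O(\ell^2D^2)$ noise coordinates in all. Since $D$ is an arbitrarily small power of $k$, a sufficiently large polynomial $k$ leaves almost every output free of error.

\section{Discussion}

We have shown that LPN over a large prime field and DLIN suffice for indistinguishability obfuscation. Earlier constructions assumed a problem with local constraints in order to keep sparse noise from spreading. Here the required locality comes from an unconditional identity for matrix products. Proposition~\ref{prop:encode} does not use the bilinear map, and it may be useful in other settings where a dealer prepares many evaluations at once.

The result has limitations. First, DLIN is broken by quantum algorithms, so the construction is not post-quantum. Second, as in the earlier work, the field of the LPN assumption must match the order of the bilinear group. We do not obtain iO from DLIN and binary LPN, nor do we construct a generator in $\mathsf{NC}^0$ with polynomial stretch. Third, the exponents arising from Lemma~\ref{lem:thin} are very large, so the theorem is a statement about feasibility. Whether either remaining assumption can be removed is open.

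\section{Appendix}

This appendix contains the proofs of the three lemmas.

\medskip\noindent\textbf{Sparse corrections (Lemma~\ref{lem:sparse})}: For (a), order the $H^2$ repetitions. The numbers of noiseless repetitions between consecutive noisy ones are independent geometric variables. The binary digits of such a variable are independent, and digit $a\ge0$ equals one with probability $\theta^{2^a}/(1+\theta^{2^a})$, where $\theta=1-\eta$. We sample the first $\lambda$ gaps. For each we keep $\lambda+\lceil\log_2(1/\eta)\rceil$ digits and approximate the probabilities to $2\lambda$ bits. We then attach uniform values and discard positions beyond $H^2$. The truncation of digits and probabilities causes an error of $2^{-\Omega(\lambda)}$. The probability that more than $\lambda$ repetitions are noisy is at most $(H^2\eta)^\lambda/\lambda!\le1/\lambda!$.

For (b), fix $o$ and concatenate the lists of the at most $q$ positions in $\mathcal E_o$. This gives at most $\lambda q$ candidate repetitions, and $C_o$ vanishes on every other repetition. Pairwise comparisons mark the duplicate candidates and recover, for each candidate $\nu$, the restriction of $\be_\nu$ to $\mathcal E_o$. This costs $\tO(q^2)$.

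Each candidate needs at most $q$ entries of its table. Over all $o$, this makes at most $\lambda q^2|\mathcal O|$ requests to an array of $H^2|\mathcal T|$ entries. We sort the entries and the requests together by address, placing each entry before the requests for it. One pass then copies each entry to those requests, and a second sort returns the requests to their original places. With the sorting network of \citet{bat68}, this costs $\tO(H^2|\mathcal T|+q^2|\mathcal O|)$.

Now evaluate $C_o$ on each candidate, and use one column of $U_o$ and $V_o$ per candidate. For the candidate $\nu=(\nu_1,\nu_2)$, the column of $U_o$ has the value of $C_o$ in row $\nu_1$, and the column of $V_o$ has a $1$ in row $\nu_2$. All other entries are zero, as are the columns of duplicate or empty candidates. Then $U_oV_o^\top$ is the required matrix. This last stage costs $\tO(q^2+Hq)$ for each $o$. \qed

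\medskip\noindent\textbf{Thin products (Lemma~\ref{lem:thin})}: We follow the construction of \citet{avw26}, with a longer tensor power.

\emph{The base identity.} Take seven left variables: the \emph{outer} variables $x_1,x_2,x_3$ and the \emph{inner} variables $u_{ab}$ for $a,b\in[2]$. Take seven right variables $y_1,y_2,y_3$ and $v_{ab}$ in the same way. Extend $u$ and $v$ to $3\times3$ arrays by
\[
u_{3b}=-u_{1b}-u_{2b},\qquad v_{a3}=-v_{a1}-v_{a2}\qquad(a,b\in[2]),
\]
and by $u_{a3}=v_{3b}=0$ for $a,b\in[3]$. The columns of $u$ and the rows of $v$ then sum to zero.

Let $\Sigma=[3]^2$, and define ten products of linear forms:
\[
\beta_{ab}=(x_a+u_{ab})(y_b+v_{ab})\quad\text{for }(a,b)\in\Sigma,\qquad
\beta_0=-\Bigl(\sum_ax_a\Bigr)\Bigl(\sum_by_b\Bigr).
\]
In their sum the terms $x_ay_b$ cancel against $\beta_0$, and the mixed terms vanish because of the zero sums. This gives the identity of \citet{sch81},
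\begin{equation}\label{eq:sch}
\beta_*:=\beta_0+\sum_{(a,b)\in\Sigma}\beta_{ab}=\sum_{a,b\in[2]}u_{ab}v_{ab}.
\end{equation}
For a word $w\in(\Sigma\cup\{0,*\})^L$, let $\beta_w=\beta_{w_1}\otimes\cdots\otimes\beta_{w_L}$. This is a bilinear form on pairs of arrays indexed by strings of $L$ variables. If $w$ has no star, $\beta_w$ is a product $\Phi_w\Psi_w$ of a left linear form and a right linear form, with coefficients in $\{0,\pm1\}$.

\emph{Parameters.} Let $m=\lceil\log_4r\rceil$, and pad the inner dimension with zeros to $4^m$. Fix $\alpha\in(0,1/2)$ with $2\alpha\log_2(9e/\alpha)\le\epsilon$, and fix an integer $\zeta\ge(2c+2)/\alpha$. Put
\[
t=\lceil\alpha m\rceil,\qquad L=(1+9\cdot2^\zeta)\,m,\qquad D=\sum_{j=0}^t\binom mj9^j .
\]
For large $r$ we have $t\le2\alpha m$, and so
\[
D\le(9em/t)^t\le(9e/\alpha)^{2\alpha m}\le2^{\epsilon m}\le r^\epsilon .
\]
Let $J=\lfloor\binom Lm^{1/2}\rfloor$, $N'=3^{L-m}J$ and $N=70^LN'$. Then $r^{c+2}\le N\le\poly(r)$ and $(N')^2\ge r^{c+1}$.

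\emph{Embedding the product.} Divide the rows of $X$ into $70^L$ bands of $N'$ rows, and the columns of $Y$ into $70^L$ bands of $N'$ columns. Divide each band into $J$ blocks, whose rows or columns are indexed by $[3]^{L-m}$. Assign distinct $m$-element sets $Q(e,e')\subseteq[L]$ to the pairs $(e,e')\in[J]^2$.

A band of $X$ defines a left array $\mathbf X$ as follows. Consider a string whose inner variables occupy exactly the positions $Q(e,e')$. Its outer variables spell some $a\in[3]^{L-m}$, and its inner variables spell one of the $4^m$ inner indices $\xi$. The value of $\mathbf X$ at this string is the entry $(a,\xi)$ of block $e$. At all other strings $\mathbf X$ is zero. A band of $Y$ defines a right array $\mathbf Y$ in the same way, using the entry $(\xi,b)$ of block $e'$.

Fix a row $a$ of block $e$ and a column $b$ of block $e'$. Let $w$ have stars on $Q=Q(e,e')$ and the letters $(a_l,b_l)$, in order, on the other positions. By \eqref{eq:sch}, a pair of strings contributes to $\beta_w(\mathbf X,\mathbf Y)$ only if both have inner variables on $Q$, with matching indices. The arrays are supported on strings with exactly $m$ inner variables, so all the other variables of both strings must be outer. On outer variables $\beta_{ab}$ is just $x_ay_b$. Hence $\beta_w(\mathbf X,\mathbf Y)$ is the entry of $XY$ in the chosen row and column.

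\emph{Decomposing an entry.} Call a word a \emph{box} if it has at most $m-t$ letters from $\{0,*\}$ and every $0$ precedes every star. Starting from $w$, expand the stars from left to right by \eqref{eq:sch}. Stop a branch when $t$ stars have been replaced by letters of $\Sigma$, or when no star remains.

The branches with $t$ such replacements end in boxes, and there are $\binom mt9^t$ of them. The other branches end in words without stars, and there are $\sum_{j<t}\binom mj9^j$ of them. Both numbers are at most $D$.

Let $\Pi(X,Y)$ list the values $\beta_{w'}(\mathbf X,\mathbf Y)$ for all boxes $w'$ and all pairs of bands. Let $\Phi(X)$ and $\Psi(Y)$ list the values $\Phi_{w'}(\mathbf X)$ and $\Psi_{w'}(\mathbf Y)$ for all words $w'$ without stars and all bands. Pad the three arrays with zeros to a common length, and use a zero entry for the unused terms. This gives \eqref{eq:thin}, with positions that depend only on $(i,j)$.

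\emph{Circuit size.} Computing the $10^L$ linear forms of one band takes $O(70^L)$ operations. Over all bands the cost is $O(70^{2L})=O(N^2/r^{c+1})$.

The value of a box without stars takes one multiplication. The value of any other box is the sum of ten values, obtained by replacing its first star by $0$ or by a letter of $\Sigma$. Each of these ten words is a box with fewer stars. So each box costs $O(1)$ operations.

To count the boxes, let $E_j=\binom Lj9^{L-j}$. For $1\le j\le m$,
\[
\frac{E_{j-1}}{E_j}=\frac{9j}{L-j+1}\le2^{-\zeta}.
\]
There are $(j+1)E_j$ boxes with exactly $j$ letters from $\{0,*\}$. Moreover $E_m\le4(N')^2$ and $2^{\zeta t}\ge r^{c+1}$. The number of boxes is therefore at most
\[
(m+1)\sum_{j\le m-t}E_j\ \le\ 2(m+1)\,2^{-\zeta t}E_m\ \le\ \frac{8(m+1)(N')^2}{r^{c+1}}.
\]
Summing over the $70^{2L}$ pairs of bands, and including the $O(Nr)$ inputs, the circuit has size $O(mN^2/r^{c+1})$. For large $r$ this is at most $N^2/r^c$. \qed

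\medskip\noindent\textbf{Garbling (Lemma~\ref{lem:garble})}: We first need secret-key encryption of logarithmic depth. The key is a uniform $\bs\in\F^{k_1}$, where $k_1=\lceil\log_2p\rceil$. A bit $b$ is encrypted as $(A,\ A\bs+\be+b\mathbf 1)$. Here $A$ is uniform with $\lambda$ rows, and $\be$ is noise of rate $k_1^{-\delta}$, replaced by zero if at least half of its entries are nonzero. The replacement occurs with probability $2^{-\Omega(\lambda)}$, so LPN gives security against chosen-plaintext attacks. Decryption by majority is always correct.

Field elements are sampled by reducing $(k_1+\lambda)$-bit integers modulo $p$, and noise positions by comparison with a constant. Key generation and encryption thus have depth $O(\log\lambda)$ as functions of their random bits \citep{bch86}. Longer messages are encrypted bit by bit.

We also use a pseudorandom function of unrestricted depth. DLIN gives one with values in the group, by a polynomial-time reduction \citep{lw09}. Since $p\ge2^\lambda$, hashing these values gives pseudorandom bits with statistical error $2^{-\Omega(\lambda)}$.

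Next recall Yao's garbling with permutation bits \citep{yao86,lp09}, instantiated with the encryption above. Each wire receives two keys and a permutation bit, and each gate receives a table of four double encryptions. Evaluation is always correct. The tables, the output decoding bits and one label per input wire can together be simulated from the circuit and its output, by a polynomial-time reduction. Each bit of the garbling is obtained by a constant number of nested selections and encryptions, so it has a formula of size $\poly(\lambda)$.

The garbling of $(f,x)$ consists of at most $M$ pieces: input labels, gate tables and output decoding bits. Each piece depends on its own coins, the coins of at most three wires, and at most one bit of $x$. Derive all these coins by applying the pseudorandom function, with a key generated from the string $K$, to the names of the wires and gates. Then piece $\kappa$ equals $\mathsf{Piece}(x,K,d_\kappa)$. Here $\mathsf{Piece}$ is a fixed circuit of size $\poly(\lambda,n)$, and the descriptor $d_\kappa\in\{0,1\}^{O(\lambda)}$ depends only on $f$.

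Let $\Gb(x,K,\rho)$ be the garbling of $\mathsf{Piece}$ with coins $\rho$, together with the labels of the actual bits of $(x,K)$ and both labels of every descriptor bit. Let $J_\kappa$ contain all positions except those of the descriptor labels that disagree with $d_\kappa$. For unused indices $\kappa$, let $J_\kappa$ be empty. Choose $R$ to bound $n$, $\log_2p$, and all the lengths and formula sizes, and pad with dummy bits.

Evaluating the restricted garblings recovers the pieces, and evaluating the pieces recovers $f(x)$. For security, first simulate each restricted garbling from $\mathsf{Piece}(x,K,d_\kappa)$, using the independence of the $\rho_\kappa$. After this step $K$ is used only to evaluate the pseudorandom function, which we replace by a random function. The pieces are then a fresh garbling of $(f,x)$, and this can be simulated from $f$ and $f(x)$. \qed

\end{document}
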